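\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sq}{\mathsf{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Fr}{\mathrm{Fr}}
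\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title[Shimura curves over anticyclotomic towers]{Mordell's conjecture for Shimura curves over anticyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Parshin and Zarhin conjectured that a curve of genus at least two has finitely many points over the cyclotomic $\Z_p$-extension of a number field. Over anticyclotomic towers, Heegner points rule out such a statement. We prove that on compact Shimura curves over $\Q$ of sufficiently deep level they are the only obstruction: all but finitely many points over the tower are Heegner points. When $2$ and $3$ split in the imaginary quadratic field and the discriminant of the curve is sufficiently divisible, we prove at every level that all points over the tower are CM points. The main step is the finite generation of a pro-$r$ Galois group, obtained by reducing elliptic units modulo an inert prime.
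\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Mordell's conjecture in $\Z_p$-towers}

Let $X$ be a curve of genus at least $2$ over a number field, and let $p$ be a prime. By Faltings' theorem \cite{Fa}, $X$ has finitely many points over each layer of a $\Z_p$-extension. Parshin and Zarhin \cite[p.~91]{ZP} conjectured that, for the cyclotomic $\Z_p$-extension, the union of these sets is finite. This would follow from Mazur's conjecture \cite{Ma} that Mordell--Weil groups stay finitely generated in that tower. For modular curves over $\Q$ it follows in this way from the theorems of Kato \cite{Ka} and Rohrlich \cite{Ro}.

The anticyclotomic tower behaves differently. Let $K$ be an imaginary quadratic field, let $K[n]$ be its ring class field of conductor $n$, and put
\[
\cS=\{p\}\cup\{\text{primes that split in }K\}.
\]
Fix a positive integer $c$ whose prime factors lie in $\cS$. The field
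\[
L=K[cp^\infty]=\bigcup_nK[cp^n]
\]
is a finite extension of the anticyclotomic $\Z_p$-extension $K_\infty$ of $K$. Let $B/\Q$ be a quaternion algebra with maximal order $\cO_B$ and discriminant $D$, where
\begin{equation}\tag{Heeg}\label{heeg}
\text{$D>1$ has an even number of prime factors, all inert in $K$.}
\end{equation}
Each open subgroup $U\subset\hat\cO_B^\times$ defines a Shimura curve $X_U$ over $\Q$. For Eichler level $N$, prime to $D$, we denote it by $X_0^D(N)$. By a \emph{Heegner point} we mean a point with complex multiplication by $K$.

Suppose that $N$ is a product of split primes and that $p\nmid ND$. Then $X_0^D(N)(L)$ contains Heegner points of every conductor $p^n$, and these force every non-zero quotient of the Jacobian to have infinite rank over $L$ (see \cite{CV2}). So the literal analogue of the conjecture of Parshin and Zarhin is false, and no argument based on bounded rank is available. In this setting their problem takes the following form.

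\begin{question}\label{q}
Suppose that the components of $X_U$ have genus at least $2$. Are all but finitely many points of $X_U(L)$ Heegner points?
\end{question}

We know of no printed statement of the question in this form, and of no earlier answer for a curve having infinitely many Heegner points over $L$.

\subsection{Statement of the results}

Our first theorem answers Question~\ref{q} for all $K$, $p$, $c$ and $D$ as above, once the level is deep enough at a single prime.

\begin{ThmA}
Assume \eqref{heeg}. Assume also that, for some $r\in\cS$, the image of $U$ in $B_r^\times/\Q_r^\times$ is a torsion-free pro-$r$ group. Then all but finitely many points of $X_U(L)$ are Heegner points.
\end{ThmA}

The hypothesis holds for every sufficiently small $U$. For example, it holds if the elements of $U$ are scalar modulo an odd split prime. For Eichler levels we obtain the following.

\begin{cor}\label{cor:eichler}
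Assume \eqref{heeg}, and that either $4\mid N$ and $2\in\cS$, or $9\mid N$ and $3\in\cS$. Then all but finitely many points of $X_0^D(N)(L)$ are Heegner points. If moreover $K_\infty\neq K[p^\infty]$, as happens when $p\geqslant11$ is unramified in $K$, then $X_0^D(N)(K_\infty)$ is finite.
\end{cor}

For sufficiently divisible discriminants the condition on the level can be dropped, and the conclusion becomes stronger.

\begin{ThmB}
Assume that $2,3\in\cS$. There is a product $D_0$ of distinct inert primes, depending only on $K$, $p$ and $c$, with the following property. If $D$ satisfies \eqref{heeg} and $D_0\mid D$, then for every $U$ all points of $X_U(L)$ are CM points, and all but finitely many are Heegner points.
\end{ThmB}

Both theorems rest on a finiteness property of the field $L$.

\begin{ThmC}
Let $r\in\cS$, let $S\subset\cS$ be finite, and let $\ell\neq p$ be any prime inert in $K$. Consider the maximal pro-$r$ extension of $L$ that is unramified outside $S$ and in which all primes above $\ell$ split completely. Its Galois group is topologically finitely generated.
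\end{ThmC}

These results do not answer Question~\ref{q} in every case. In particular, level one with a prescribed small $D$ remains open. They say nothing about the modular curves, where $D=1$, or about the cyclotomic conjecture.

\subsection{Plan of the proofs}

We follow the strategy of Faltings and count Galois representations. Siksek and Visser \cite{SV} showed that the Shafarevich conjecture fails over cyclotomic $\Z_p$-extensions, which blocks this strategy there. In our setting there is an extra constraint. A prime $\ell\neq p$ dividing $D$ splits completely in $L/K$, and the abelian surfaces classified by $X_U$ have supersingular reduction above $\ell$. Their projective $r$-adic representations are therefore trivial at each of the infinitely many primes of $L$ above $\ell$. By Theorem~C they all factor through one finitely generated group. We then use Frobenius traces at inert primes to separate isogeny classes.

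Let $K_i$ be the $i$-th layer of $K_\infty$. Theorem~C reduces to bounding, independently of $i$, the kernel of
\[
H^1(G_{K_i,S},k(\chi))\longrightarrow\bigoplus_{v\mid\ell}H^1_{\rm ur}(K_{i,v},k(\chi))\simeq k[\Gal(K_i/K)],
\]
where $\chi$ is a ring class character with values in a finite field $k$ of characteristic $r$. Elliptic units give classes on the left, whose images define an element $\Theta\in k[[\Gal(K_\infty/K)]]$. In Section~\ref{sec:theta} we prove that $\Theta$ generates an ideal of finite codimension. This bounds the cokernel of the map. By Thaine's method it also bounds the dual Selmer group, so that the source has dimension $p^i+O(1)$. Together the two estimates bound the kernel.

Several of the techniques are borrowed. The use of equidistribution of CM points, and the separate treatment of the rational part of the Galois group, are due to Vatsal \cite{Va1,Va2} and Cornut \cite{Co}; we use the form in \cite{CV1}. Cornut also combined equidistribution with Ihara's theorem \cite{Ih}, to study Heegner points. The trace argument for $r\neq p$ goes back to Washington \cite{Wa}. Hida \cite{Hi1,Hi2} used $q$-expansions and unipotent translates of CM points to study Hecke $L$-values modulo an ordinary prime. The annihilation argument is that of Thaine \cite{Th} and Rubin \cite{Ru}.

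\section{Elliptic units}\label{sec:units}

We regard $\Qb$ as a subfield of $\C$. We write $G_F$ for the absolute Galois group of $F$, and $G_{F,S}$ for its largest quotient unramified outside $S$. Let $\cO=\Z+\Z\vartheta$ be the ring of integers of $K$, and put $\cO_n=\Z+p^n\cO$. In Sections~\ref{sec:units}--\ref{sec:selmer} we fix:
\begin{itemize}
\item a prime $r\in\cS$, and a finite set $S\subset\cS$ with $p,r\in S$ and $\#S\geqslant2$;
\item an inert prime $\ell\neq p$;
\item a finite field $k$ of characteristic $r$; if $r\neq p$ we require $\mu_p\subset k$, and $\mu_4\subset k$ if in addition $p=2$;
\item a character $\chi:G_K\to k^\times$ factoring through a ring class field whose conductor is supported on $S$;
\item a split prime $a\geqslant5$ outside $S$, and a prime $\mathfrak a$ of $K$ above $a$.
\end{itemize}
Among the positive integers whose set of prime factors is $S\smallsetminus\{p\}$, let $f$ be the least one such that $\chi$ factors through $K[fp^\infty]$. Put $m=fp$. Then $m\geqslant6$ and $r\mid m$.

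\subsection{Theta functions}

\begin{lem}\label{lem:theta}
Let $E$ be an elliptic curve over a scheme on which $a$ is invertible, and let $C\subset E$ be a subgroup of order $a$. There is a unique unit $\theta_{E,C}$ on $E\smallsetminus C$ that has divisor $a(0)-C$ and is fixed by the norm maps $[2]_*$ and $[3]_*$. It is compatible with base change, and $\varphi_*\theta_{E,C}=\theta_{E',\varphi(C)}$ for every isogeny $\varphi:E\to E'$ of degree prime to $a$.
\end{lem}

\begin{proof}
We repeat the argument of \cite[Prop.~1.3]{Ka}. The points of $C$ sum to zero, so locally on the base there is a function $h$ with the given divisor. We have $[n]_*h=c_nh$ for $n=2,3$, with $c_n$ a unit on the base. Since the two norms commute, $c_3^3=c_2^8$, and hence $c_2^{-3}c_3h$ is fixed by both. Two solutions differ by a unit $u$ with $u^3=u^8=1$, so they are equal. Uniqueness gives the gluing and the remaining assertions.
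\end{proof}

\subsection{The modular tower}

In this section and the next, hats and finite adeles omit the prime $\ell$ unless the contrary is said. Let $\mathbb V=K\otimes\mathbb A_f$, and let $\mathbf G\supset\mathbb V^\times$ be its group of $\mathbb A_f$-linear automorphisms.

For $M\geqslant3$ prime to $\ell$, let $Y(M)$ be the moduli scheme over $\Z_{(\ell)}$ of elliptic curves $E$ with an isomorphism of groups $\cO/M\simeq E[M]$. The limit $\cY=\varprojlim Y(M)$ classifies, up to prime-to-$\ell$ isogeny, pairs $(E,\alpha)$ with $\alpha$ an isomorphism from $\mathbb V$ to the adelic Tate module of $E$. The group $\mathbf G$ acts on the right by $(E,\alpha)h=(E,\alpha\circ h)$. Put
\[
Y^\flat(M)=Y(M)/(\Z/M)^\times,\qquad \cY^\flat=\varprojlim Y^\flat(M).
\]
Then $\mathbf G$ acts on $H^1(\cY^\flat,k)=\varinjlim H^1(Y^\flat(M),k)$ with open stabilizers.

The Weil pairing gives a primitive $r$-th root of unity on $Y(M)$ when $r\mid M$. It therefore gives a Kummer map $\kappa$ from units to $H^1(\,\cdot\,,\F_r)$. For a unit $u$ on $\cY$ and $h\in\mathbf G$ we have
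\begin{equation}\label{eq:eps}
h^*\kappa(u)=\varepsilon(h)\,\kappa(h^*u).
\end{equation}
Here $\varepsilon:\mathbf G\to\F_r^\times$ is a character that factors through the determinant and is trivial on $\GL(\cO\otimes\Z_q)$ for $q\neq r$.

We define a unit $g$ on $\cY$. Represent a point by the pair $(E,\alpha)$ for which $\alpha(\hat\cO)$ is the integral Tate module, and put
\[
g(E,\alpha)=\theta_{E,C}(\alpha(1/m)),\qquad C=\alpha(\mathfrak a^{-1}\hat\cO/\hat\cO).
\]
This unit lives on $Y=\cY/H$, where $H$ consists of the $h\in\GL(\hat\cO)$ that are congruent to $1$ modulo $m$ and preserve $\mathfrak a^{-1}\hat\cO$.

The group $Z=(\Z/m)^\times/\{\pm1\}$ acts freely on $Y$. Indeed, if an automorphism of an elliptic curve is scalar on the $m$-torsion, then $m^2$ divides its discriminant, so it is $\pm1$. We may thus define
\[
\xi={\rm cor}_{Y\to Y/Z}\,\kappa(g)\in H^1(Y/Z,\F_r).
\]
We regard $\xi$ as a class on $\cY^\flat$. Its pullback to $\cY$ is $\sum_{b\in Z}b^*\kappa(g)$.

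\subsection{Norm-compatible classes}

Let $x_0\in\cY(\Qb)$ be the curve $\C/\cO$ with its natural trivialization. By the main theorem of complex multiplication, the reciprocity map $t\mapsto\sigma_t$ can be normalized so that
\begin{equation}\label{eq:rec}
\sigma_t(x_0h)=x_0th\qquad(t\in\mathbb V^\times,\ h\in\mathbf G).
\end{equation}
Define $d_n\in\GL(K\otimes\Q_p)\subset\mathbf G$ by $1\mapsto1$ and $\vartheta\mapsto p^n\vartheta$. Put
\[
x_n=x_0d_n,\qquad u_n=g(x_n).
\]
Thus $u_n$ is the value of a theta function at the point $1/m$ of $\C/\cO_n$. It is a unit outside $ma$.

By \eqref{eq:rec}, the image of $x_n$ in $Y$ is defined over the class field $R_n$, unramified at $\ell$, attached to the group of units of $\hat\cO_n$ congruent to $1$ modulo $m\hat\cO_n$. This field contains $\mu_r$ and $L_n=K[mp^n]$. The group $\Gal(R_n/L_n)$ is $Z$, acting through scalars.

Fix a primitive $r$-th root of unity in $\Qb$. For $u\in R_n^\times$ let $\kappa(u):G_{R_n}\to\F_r$ be the resulting Kummer character, and put
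\[
z_n={\rm cor}_{R_n/L_n}\kappa(u_n)\in\Hom(G_{L_n},\F_r).
\]

\begin{lem}\label{lem:norm}
We have ${\rm cor}_{L_{n+1}/L_n}z_{n+1}=z_n$. Moreover, up to a factor in $\F_r^\times$, the class $z_n$ is the pullback of $\xi$ along the image of $x_n$ in $(Y/Z)(L_n)$.
\end{lem}

\begin{proof}
The group $\Gal(R_{n+1}/R_n)$ is represented by the ideles with $p$-component $1+jp^{n+1}\vartheta$, for $0\leqslant j<p$. They preserve $\hat\cO_{n+1}$, and they move the point $1/m$ through a fibre of $\C/\cO_{n+1}\to\C/\cO_n$. By Lemma~\ref{lem:theta}, the norm of $u_{n+1}$ is $u_n$. This proves the first claim.

The fibre of $Y\to Y/Z$ over the image of $x_n$ is ${\rm Spec}\,R_n$, and corestriction commutes with base change. This proves the second claim. The factor comes from comparing the two chosen roots of unity.
\end{proof}

\subsection{Thaine's relation}

Put $S'=S\cup\{a\}$. A tilde denotes a lift to $G_K$.

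\begin{prop}\label{prop:thaine}
Let $R=R_n$ and $u=u_n$. Let $\eta$ be a continuous homomorphism from $G_R$ to a finite $\F_r$-vector space. Assume that $\eta$ is everywhere unramified and is trivial on the decomposition groups above $S'$. Then
\[
\sum_{\sigma\in\Gal(R/K)}\kappa(\sigma u)(\gamma)\cdot\eta(\tilde\sigma^{-1}\gamma\tilde\sigma)=0\qquad\text{for all }\gamma\in G_R.
\]
\end{prop}

\begin{proof}
The $\kappa(\sigma u)$ and the conjugates of $\eta$ cut out a finite abelian extension of $R$. Choose a prime $\mathfrak Q$ of $R$ whose Frobenius in that extension is $\gamma$, lying over a rational prime $q\notin S'$ that splits completely in $R$. Let $\mathfrak q=\mathfrak Q\cap\cO$. Note that $r\mid q-1$.

Write $u=\theta_{E,C}(P)$ with $E=\C/\cO_n$. Choose $0\neq Q\in E[\mathfrak q]$ and put $u'=\theta_{E,C}(P+Q)$. Then $u'$ is a unit outside $S'$. It lies in the abelian extension $R'$ of $K$ obtained by adding $\mathfrak q$ to the modulus of $R$. The group $\Gal(R'/R)\simeq(\cO/\mathfrak q)^\times$ permutes the choices of $Q$ simply transitively. The extension $R'/R$ is totally ramified above $\mathfrak q$ and unramified away from $\mathfrak q m$.

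By Lemma~\ref{lem:theta}, applied to $E\to E/E[\mathfrak q]$, and by \eqref{eq:rec},
\[
u\cdot N_{R'/R}(u')={\rm Frob}_{\mathfrak q}(u)=u.
\]
Hilbert's Theorem 90 gives $u'=\sigma_0\beta/\beta$, where $\sigma_0$ generates $\Gal(R'/R)$. Also $u'\equiv u$ modulo every prime above $\mathfrak q$, because $Q$ reduces to zero there.

Let $n_\sigma$ be the valuation of $\beta$ at the prime of $R'$ above $\sigma^{-1}\mathfrak Q$, and let $\pi$ be a uniformizer at that prime. The residue $t$ of $\sigma_0\pi/\pi$ generates $\F_q^\times$. It does not depend on $\sigma$, since $R'/K$ is abelian. Hence $\sigma u\equiv t^{n_\sigma}\pmod{\mathfrak Q}$. So $\kappa(\sigma u)(\gamma)$ equals $n_\sigma$ times an element of $\F_r^\times$ independent of $\sigma$.

The element $N_{R'/R}\beta$ has valuation $n_\sigma$ at $\sigma^{-1}\mathfrak Q$. At every other prime outside $S'$ its valuation is divisible by $q-1$, because there $R'/R$ is unramified and the ideal $(\beta)$ is invariant. Artin reciprocity now gives $\sum_\sigma n_\sigma\,\eta({\rm Frob}_{\sigma^{-1}\mathfrak Q})=0$, which is the assertion.
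\end{proof}

\section{Theta elements}\label{sec:theta}

Fix a prime of $\Qb$ above $\ell$. Let $\red$ denote reduction at this prime, and let $\Fr\in G_K$ be a Frobenius element at it. Since $\ell$ is inert, $\Fr$ lies in every $G_{L_n}$. Put $G_n=\Gal(L_n/K)$ and
\[
\Theta_n=\sum_{\sigma\in G_n}z_n(\tilde\sigma^{-1}\Fr\,\tilde\sigma)\,\sigma\in\F_r[G_n].
\]
These elements are compatible by Lemma~\ref{lem:norm}. Let $\Gamma=\Gal(K_\infty/K)$ and $\Lambda=k[[\Gamma]]$, and define $\psi:G_K\to\Lambda^\times$ by $\psi(\sigma)=\chi(\sigma)[\sigma|_{K_\infty}]$. Let $\Theta\in\Lambda$ be the image of $\varprojlim\Theta_n$ under $\psi$. The aim of this section is the following result.

\begin{thm}\label{thm:theta}
The ideal $\Theta\Lambda$ is open in $\Lambda$.
\end{thm}

\subsection{Supersingular points}

Every supersingular elliptic curve in characteristic $\ell$ has a model over $\F_{\ell^2}$ with Frobenius $-\ell$. So all supersingular points of $Y^\flat(M)$ are rational over $\F_{\ell^2}$. Given $\xi'\in H^1(Y^\flat(M),k)$ and a supersingular point $y$ of $Y(M)$ or of $\cY$, let
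\[
\xi'(y)\in H^1(\F_{\ell^2},k)=k
\]
be the pullback of $\xi'$ along the image of $y$. Then $(h^*\xi')(y)=\xi'(yh)$. The reductions of the conjugates of $x_n$ are supersingular. By Lemma~\ref{lem:norm}, up to a factor in $\F_r^\times$,
\begin{equation}\label{eq:theta}
\Theta_n=\sum_{\sigma\in G_n}\xi(\red\sigma x_n)\,\sigma.
\end{equation}

A geometric component of $Y(M)$ in characteristic $\ell$ has a model over $\F_{\ell^2}$ whose Frobenius is the usual one composed with the scalar $\ell^{-1}$. This model maps to $Y^\flat(M)$ over $\F_{\ell^2}$, and its supersingular points are rational. We call its smooth compactification an \emph{Ihara model} of level $M$.

\begin{thm}[Ihara \cite{Ih}]\label{thm:ihara}
An Ihara model has no non-trivial connected finite \'etale cover over $\F_{\ell^2}$ in which all supersingular points split completely.
\end{thm}

\begin{cor}\label{cor:ihara}
Let $\xi'\in H^1(Y^\flat(M),k)$. Suppose that $y\mapsto\xi'(y)$ is constant on the supersingular points of one geometric component of $Y(M)$. Then $\xi'$ has trivial image in $H^1(Y(Mr)_{\Qb},k)$.
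\end{cor}

\begin{proof}
Take an Ihara model of level $Mr$ above the given component. Pull $\xi'$ back to the complement of its cusps, and subtract a class coming from $\F_{\ell^2}$ so that the result vanishes at all supersingular points.

The map from level $Mr$ to level $M$ has ramification index $r$ at every cusp, and $r\neq\ell$. By Abhyankar's lemma our class is unramified at the cusps. It is therefore zero by Theorem~\ref{thm:ihara}.

Thus $\xi'$ vanishes on one geometric component of $Y(Mr)$ in characteristic $\ell$. This curve is the complement of an \'etale divisor in a smooth proper curve over $\Z_{(\ell)}$, so specialization is an isomorphism on geometric $H^1$ with coefficients in $k$. Hence $\xi'$ vanishes on one component of $Y(Mr)_{\Qb}$. The class is defined over $\Q$, and $G_\Q$ permutes the components transitively.
\end{proof}

\subsection{Equidistribution}

An element of an abelian Galois group over $K$ is called \emph{$p$-rational} if it is the Artin symbol of an idele whose $p$-component lies in $\Q_p^\times$. The next statement is the case of \cite[Cor.~2.10 and \S3]{CV1} in which the quaternion algebra is $M_2(\Q)$ and one reduces at the single prime $\ell$.

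\begin{thm}[Cornut--Vatsal]\label{thm:cv}
Fix $M$, and let $\delta_1,\dots,\delta_t\in\Gal(K^{\rm ab}/K)$ be pairwise distinct modulo $p$-rational elements. For all large $n$ the following holds. If each $y_i$ is a supersingular point of $Y(M)$ on the same geometric component as $\red(\delta_ix_n)$, then there is $\sigma\in\Gal(K^{\rm ab}/K)$ with $\red(\sigma\delta_ix_n)=y_i$ for all $i$.
\end{thm}

Let $G_\infty=\varprojlim G_n=\Gal(K[fp^\infty]/K)$. Its torsion subgroup $\Delta$ is finite, and $G_\infty/\Delta=\Gamma$. Let $\Delta_1\subset\Delta$ be the subgroup of $p$-rational elements.

Let $d$ be the product of the primes other than $p$ that ramify in $K$. For $e\mid d$, let $\varpi_e$ be a product of uniformizers at the primes dividing $e$. For $q\mid f$, fix an isomorphism of rings $\cO\otimes\Z_q\simeq\Z_q\times\Z_q$. For $v\in(\Z/f)^\times$, write $(1,v)$ for a unit idele supported at $f$ that has this residue. Put
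\[
\mathcal D=\{(1,v)\varpi_e^{-1}:\ v\in(\Z/f)^\times,\ e\mid d\}.
\]

\begin{lem}\label{lem:delta}
The map $\delta\mapsto\sigma_\delta$ is a bijection $\mathcal D\to\Delta_1$.
\end{lem}

\begin{proof}
Here we use all finite ideles, including the place $\ell$. The kernel of their map to $G_\infty$ is $K^\times J$, where
\[
J=\Z_p^\times\times\prod_{q\neq p}(\Z_q+f\cO\otimes\Z_q)^\times.
\]
A $p$-rational element is represented by an idele $t$ with $t_p=1$. If it is torsion, then some power of $t$ lies in $\beta J$ with $\beta\in K^\times$. The $p$-component shows that $\beta\in\Q^\times$. So the ideal of $t$ equals its conjugate, and is a rational multiple of a product of ramified primes. It follows that $t\in\delta\,\Q^\times J$ for some $\delta\in\mathcal D$.

Conversely, each $\sigma_\delta$ is $p$-rational and torsion. If the quotient of two elements of $\mathcal D$ lies in $\beta J$, then again $\beta\in\Q^\times$. Valuations at the ramified primes show that the two values of $e$ agree. Then $\beta=\pm1$, and the two values of $v$ agree.
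\end{proof}

\subsection{A $q$-expansion}

Let $s\geqslant0$, and let $\nu_0\in k^\times$ have order exactly $p^s$; thus $s=0$ if $r=p$. For $0\leqslant j<p^s$ define $w_j\in\GL(K\otimes\Q_p)$ by
\[
w_j(1)=1+jmp^{-s}\vartheta,\qquad w_j(\vartheta)=\vartheta,
\]
and put
\begin{equation}\label{eq:xi'}
\xi'=\sum_{\delta\in\mathcal D}\ \sum_{0\leqslant j<p^s}\chi(\sigma_\delta)\,\nu_0^j\,(\delta w_j)^*\xi\ \in H^1(\cY^\flat,k).
\end{equation}

\begin{prop}\label{prop:qexp}
The image of $\xi'$ in $H^1(\cY_{\Qb},k)$ is non-zero.
\end{prop}

\begin{proof}
For $v_1\in(\Z/m)^\times$ and $v_2\in(\Z/f)^\times$, let $[v_1,v_2]$ be a unit idele supported at $m$, whose component at $p$ is a scalar lifting $v_1$ and whose residue at $f$ is $(v_1,v_2)$. Combine the sum over $Z$ in the pullback of $\xi$ with the sum over $\mathcal D$. By \eqref{eq:eps}, the pullback of $\xi'$ to $\cY$ is
\begin{equation}\label{eq:sum}
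\sum_hc(h)\,\kappa(h^*g),\qquad h=[v_1,v_2]\varpi_e^{-1}w_j,\quad c(h)=\chi(\sigma_{[v_1,v_2]\varpi_e^{-1}})\,\nu_0^j\,\varepsilon(h).
\end{equation}
The pairs $(v_1,v_2)$ are taken modulo $\pm1$, and we choose them with $0<v_1<m/2$.

We evaluate on the curve $\C/(\Z\tau+\Z)$. Choose $\alpha:\hat\cO\simeq\hat\Z\tau+\hat\Z$ prime by prime so that:
\begin{itemize}
\item at $p$, it sends $1$ to $\tau$ and $\vartheta$ to $1$;
\item at $q\mid f$, it sends $(v_1,v_2)$ to $v_1\tau+v_2$;
\item at $q\mid ad$, it sends the inverse of $\mathfrak a$, or of the ramified prime above $q$, to $\Z_q\tau+q^{-1}\Z_q$.
\end{itemize}
Put $\tau'=\tau+jm/p^s$. Translation by $h$ gives the lattice $\Z\tau'+e^{-1}\Z$, the subgroup generated by $1/(ae)$, and the point $(v_1\tau'+v_2')/m$. Here $v_2'\equiv v_2\pmod f$ and $p\mid v_2'$. After rescaling by $e$, these become the curve $\C^\times/Q^\Z$, the subgroup $\mu_a$ and the point $W$, where
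\[
Q=\exp(2\pi ie\tau'),\qquad W=\exp\bigl(2\pi ie(v_1\tau'+v_2')/m\bigr).
\]
Comparing divisors on the Tate curve, we find
\[
h^*g=A(Q)\,\frac{T(W,Q)^a}{T(W^a,Q^a)},\qquad T(W,Q)=\prod_{n\geqslant0}(1-Q^nW)\prod_{n\geqslant1}(1-Q^nW^{-1}),
\]
for some $A(Q)\in\C((Q))^\times$.

Let $\sq=\exp(2\pi i\tau)$. Divide the expansion of $h^*g$ by its leading term, and write the result as $1+b(h)\sq^{1/m}+\cdots$. The formula shows that $b(h)=0$ unless $e=1$ and $v_1=1$. In that case
\[
b(h)=-a\,\zeta_f^{v_2}\zeta_{p^s}^j,
\]
for fixed primitive roots of unity $\zeta_f$ and $\zeta_{p^s}$. Put $\chi'(v)=\chi(\sigma_{(1,v)})\varepsilon((1,v))$, a character of $(\Z/f)^\times$. In $k\otimes\Z[\zeta_{fp^s}]$ we obtain
\begin{equation}\label{eq:gauss}
\sum_hc(h)\otimes b(h)=-a\Bigl(\sum_v\chi'(v)\otimes\zeta_f^v\Bigr)\Bigl(\sum_j\nu_0^j\otimes\zeta_{p^s}^j\Bigr).
\end{equation}

We claim that this element is non-zero. It is a pure tensor, with one factor for each prime power $q^i$ exactly dividing $fp^s$. The kernel of $k[\Z/q^i]\to k\otimes\Z[\zeta_{q^i}]$ consists of the functions invariant under translation by $q^{i-1}$. There are three cases.
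\begin{itemize}
\item If $q=p$, the function $j\mapsto\nu_0^j$ is not invariant, since $\nu_0$ has order $p^s$.
\item If $q\mid f$ and $i=1$, the function vanishes at $0$ and not at $1$.
\item If $q\mid f$ and $i\geqslant2$, the minimality of $f$ shows that $\chi$ is non-trivial on the $(1,v)$ with $v\equiv1\pmod{f/q}$. These form a $q$-group, so $q\neq r$. Hence $\varepsilon$ is trivial on them, and $\chi'$ is primitive at $q$.
\end{itemize}
Since $a\neq r$, the claim follows.

Suppose now that \eqref{eq:sum} vanishes over $\Qb$. Apply an $\F_r$-linear form $k\to\F_r$ to the coefficients, and lift the results to integers $n_h$. Then $\prod_h(h^*g)^{n_h}$ is the $r$-th power of a modular unit of some congruence level. Divided by its leading term, that unit has the expansion
\[
1+\frac1r\Bigl(\sum_hn_hb(h)\Bigr)\sq^{1/m}+\cdots.
\]
Such an expansion has algebraic integer coefficients (cf.\ \cite[Ch.~4]{KL}). Indeed, both it and its inverse have bounded denominators and constant term $1$, and each Gauss norm is multiplicative. So $r$ divides $\sum n_hb(h)$. As this holds for every linear form, \eqref{eq:gauss} is zero, a contradiction.
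\end{proof}

\subsection{Proof of Theorem~\ref{thm:theta}}

Suppose that $\Theta\Lambda$ is not open. We first find $s$ and $\nu_0$ as above such that, for infinitely many $n$,
\begin{equation}\label{eq:vanish}
\sum_{\delta\in\Delta}\ \sum_{0\leqslant j<p^s}\chi(\delta)\,\nu_0^j\,\xi\bigl((\red\sigma\delta x_n)w_j\bigr)=0\qquad\text{for all }\sigma\in\Gal(K^{\rm ab}/K).
\end{equation}
Here the elements of $\Delta$ are lifted arbitrarily to $\Gal(K^{\rm ab}/K)$. Let $N_n=\ker(G_\infty\to G_n)$. For large $n$ we have $N_n\simeq\Z_p$ and $N_{n+1}=N_n^p$, and $\chi$ is trivial on $N_n$.

If $r=p$, then $\Lambda\simeq k[[X]]$, so $\Theta=0$. Project to the group ring of $G_n/\Delta$ and use \eqref{eq:theta}. This gives \eqref{eq:vanish} with $s=0$.

If $r\neq p$, then $\Lambda$ is a product of finite fields, indexed by the conjugacy classes of characters $\nu:\Gamma\to\bar k^\times$. So $\nu(\Theta)=0$ for infinitely many $\nu$. Define $s$ by $\mu_{p^\infty}(k)=\mu_{p^s}$. For such a $\nu$ of large order, choose $n$ so that the kernel of $\nu$ on $G_\infty$ is $\Delta\times N_n$. Then $\nu^{-1}(\mu_{p^s})=\Delta\times N_{n-s}$.

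The degree $[k(\nu):k]$ is a power of $p$, and every value of $\nu$ outside $\mu_{p^s}$ has trace zero to $k$. Taking the trace of $\nu(\sigma)^{-1}\nu(\Theta)=0$ gives
\[
\sum_{\delta\in\Delta}\ \sum_{\gamma\in N_{n-s}/N_n}\chi(\delta)\,\nu(\gamma)\,\xi(\red\sigma\delta\gamma x_n)=0 .
\]
Let $t_j$ be the idele with $p$-component $1+jmp^{n-s}\vartheta$. For large $n$, the map $j\mapsto\sigma_{t_j}$ is an isomorphism $\Z/p^s\simeq N_{n-s}/N_n$. Hence $\nu(\sigma_{t_j})=\nu_0^j$ with $\nu_0$ of order $p^s$, and one value of $\nu_0$ occurs for infinitely many $n$. By \eqref{eq:rec},
\[
\sigma_{t_j}x_n=x_n\cdot d_n^{-1}t_jd_n.
\]
The element $d_n^{-1}t_jd_n$ sends $1$ to $1+jmp^{-s}\vartheta$ and $\vartheta$ to $\vartheta+O(p^{n-s})$, so it tends to $w_j$. Since $\xi$ has an open stabilizer, we obtain \eqref{eq:vanish}.

Now let $\delta_1,\dots,\delta_t$ be lifts of representatives for $\Delta/\Delta_1$. They are pairwise distinct modulo $p$-rational elements. Each $\delta\in\mathcal D$ commutes with $d_n$, so $\sigma_\delta x_n=x_n\delta$. By Lemma~\ref{lem:delta}, equation \eqref{eq:vanish} becomes
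\[
\sum_{i=1}^t\chi(\delta_i)\,\xi'(\red\sigma\delta_ix_n)=0\qquad\text{for all }\sigma,
\]
with $\xi'$ as in \eqref{eq:xi'}. This class comes from some $Y^\flat(M)$, with $M$ independent of $n$.

Take $n$ large. By Theorem~\ref{thm:cv}, the first point in this sum can be moved through all supersingular points of its component while the others stay fixed. Hence $\xi'$ is constant on those points. By Corollary~\ref{cor:ihara}, this contradicts Proposition~\ref{prop:qexp}. \qed

\section{Selmer groups}\label{sec:selmer}

Let $\Lambda_i=k[\Gal(K_i/K)]$, and let $\omega$ be the mod $r$ cyclotomic character. Consider the $G_{K,S'}$-modules
\[
T_i=\Lambda_i(\psi),\qquad W_i=\Hom(T_i,\mu_r)\simeq\Lambda_i(\omega\psi^{-1}).
\]
By Shapiro's lemma, their cohomology is that of $k(\chi)$ and $k(\omega\chi^{-1})$ over $K_i$. Let $\Sel_0(W_i)\subset H^1(G_{K,S'},W_i)$ consist of the classes that are trivial at all primes above $S'$. Dimensions are taken over $k$.

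\begin{prop}\label{prop:strict}
The dimension of $\Sel_0(W_i)$ is bounded independently of $i$.
\end{prop}

\begin{proof}
Choose $n$ such that $G_{L_n}$ acts trivially on $T_i$. Put $R=R_n$ and
\[
z={\rm cor}_{L_n/K}(z_n\otimes1)\in H^1(G_{K,S'},T_i).
\]
The restriction of $z$ to $G_{L_n}$ is an equivariant homomorphism, and by the definition of $\Theta$,
\begin{equation}\label{eq:zFr}
z(\Fr)=\Theta\quad\text{in }\Lambda_i.
\end{equation}
Let $\eta\in\Sel_0(W_i)$. For $\gamma\in G_R$ we have
\[
z(\gamma)=\sum_{\sigma\in\Gal(R/K)}\psi(\sigma)\omega(\sigma)^{-1}\kappa(\sigma u_n)(\gamma),\qquad
\eta(\tilde\sigma^{-1}\gamma\tilde\sigma)=\psi(\sigma)\omega(\sigma)^{-1}\eta(\gamma).
\]
So Proposition~\ref{prop:thaine} says that $z(\gamma)\eta(\gamma)=0$ for all $\gamma\in G_R$.

The ring $\Lambda_i$ is a product of local principal ideal rings. In one factor, consider the ideals generated by $z(G_R)$ and by $\eta(G_R)$, and suppose that both are non-zero. The $\gamma$ for which $z(\gamma)$ fails to generate the first ideal form a proper subgroup of $G_R$, and likewise for $\eta$. A group is not the union of two proper subgroups, so the product of the two ideals is zero. Thus $z(G_R)$ annihilates $\eta(G_R)$.

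Let $\gamma_0\in G_K$ lift a generator of $\Gamma$. The commutator of $\gamma_0$ and $\Fr$ lies in $G_R$, and $z$ sends it to $(\psi(\gamma_0)-1)\Theta$. Hence $(\psi(\gamma_0)-1)\Theta\eta$ comes from $H^1(\Gal(R/K),W_i)$. Since $\Gal(R/K)$ is abelian, this group is killed by $\psi(\gamma_0)-\omega(\gamma_0)$. Therefore $\Sel_0(W_i)$ is killed by
\[
(\psi(\gamma_0)-1)(\psi(\gamma_0)-\omega(\gamma_0))\,\Theta.
\]
By Theorem~\ref{thm:theta}, this element generates an open ideal of $\Lambda$. That ideal contains $[\gamma_0]^{p^b}-1$ for some $b$ independent of $i$. For $i\geqslant b$ it follows that
\[
\Sel_0(W_i)\subset H^1(G_{K_i,S'},k(\omega\chi^{-1}))^{\Gal(K_i/K_b)}.
\]
By inflation and restriction, the dimension of the right side is at most
\[
\dim H^1(G_{K_b,S'},k(\omega\chi^{-1}))+1.\qedhere
\]
\end{proof}

For a finite $G_{K_\infty,S}$-module $V$, let $\Sel_\ell(V)\subset H^1(G_{K_\infty,S},V)$ consist of the classes that are trivial at every prime above $\ell$.

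\begin{thm}\label{thm:selmer}
The group $\Sel_\ell(k(\chi))$ is finite.
\end{thm}

\begin{proof}
Poitou--Tate duality gives
\[
\dim H^2(G_{K,S'},T_i)\leqslant\dim\Sel_0(W_i)+\sum_{v\mid S'}\dim H^0(K_v,W_i).
\]
The primes in $\cS$ are finitely decomposed in $K_\infty$, so the last sum is bounded. By Proposition~\ref{prop:strict} and the global Euler characteristic formula,
\[
\dim H^1(G_{K,S'},T_i)=p^i+O(1).
\]
Evaluation at $\Fr$ is a $\Lambda$-linear map from this group to $\Lambda_i$. Its image contains $\Theta\Lambda_i$ by \eqref{eq:zFr}, so it has dimension $p^i-O(1)$ by Theorem~\ref{thm:theta}. The kernel therefore has bounded dimension.

By Shapiro's lemma, this kernel consists of the classes in $H^1(G_{K_i,S'},k(\chi))$ that are trivial at every prime above $\ell$. Since $\ell$ splits completely in $K_\infty/K$, the direct limit of the kernels contains $\Sel_\ell(k(\chi))$.
\end{proof}

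\section{Quaternionic abelian surfaces}\label{sec:qm}

In this section we assume \eqref{heeg} and that $U\supset\hat\Z^\times$. Hats now include all primes.

\subsection{Galois representations}

The curve $X_U$ is the coarse moduli space of abelian surfaces with an action of $\cO_B$ and a level $U$ structure. Let $x\in X_U(F)$ be a non-CM point, where $F\supset K$ is a number field. Since $F$ splits $B$, the surface $A_x$ and its $\cO_B$-action can be defined over $F$, by \cite[Thm.~1.1]{Jo}. Its geometric endomorphism algebra is $B$, and its only $\cO_B$-linear automorphisms are $\pm1$.

The adelic Tate module of $A_x$ is free of rank one over $\hat\cO_B$. We thus obtain a representation
\[
\rho_x=(\rho_{x,r})_r:G_F\longrightarrow U,
\]
whose reduced norm is the cyclotomic character. Over $\Qb_r$, the $r$-adic Tate module is the sum of two copies of the two-dimensional representation $\rho_{x,r}$. By Ohta's theorem \cite{Oh}, \emph{the image of $\rho_x$ is open in $\hat\cO_B^\times$}. Let $\bar\rho_{x,r}$ be the projection of $\rho_{x,r}$ to $B_r^\times/\Q_r^\times$.

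\begin{lem}\label{lem:local}
Let $v\mid q$ be a prime of $F$, and let $r\neq q$.
\begin{enumerate}
\item Inertia at $v$ has finite image under $\rho_{x,r}$.
\item The characteristic polynomial of an inertia element or a Frobenius element at $v$ lies in $\Z[X]$ and is independent of $r$. For a Frobenius element, its roots have absolute value $(Nv)^{1/2}$.
\item If $q\mid D$, the decomposition group at $v$ has finite image under $\bar\rho_{x,r}$.
\end{enumerate}
\end{lem}

\begin{proof}
A quaternion division algebra has no non-zero module of dimension at most $2$ over its centre. Applied to the character group of the toric part of the semistable reduction, this shows that $A_x$ has potentially good reduction. Parts (1) and (2) then follow from \cite[Thms.~2 and 3]{ST}.

If $q\mid D$, the same remark applies to the action of $B_q$ on the \'etale part of the $q$-divisible group of the reduction. So the reduction is an abelian surface of $q$-rank zero. It is therefore supersingular, and a power of its Frobenius is scalar. This gives (3).
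\end{proof}

\subsection{Isogeny classes}

Fix a prime $r$. Put $t_x=\tr\Ad\bar\rho_{x,r}$, where $\Ad$ is the three-dimensional adjoint representation. Every element of $\Gal(L/\Q)$ outside $\Gal(L/K)$ is an involution. So $\gamma^2\in G_L$ for every $\gamma\in G_\Q\smallsetminus G_K$.

\begin{prop}\label{prop:goursat}
Let $x,x'\in X_U(L)$ be non-CM points with $t_x(\gamma^2)=t_{x'}(\gamma^2)$ for all $\gamma\in G_\Q\smallsetminus G_K$. Then $A_{x'}$ is isogenous over $\Qb$ to $A_x$ or to its complex conjugate.
\end{prop}

\begin{proof}
Let $F\subset L$ be a ring class field over which both points are defined, and let $\iota$ be complex conjugation. For $h\in G_F$ put
\[
\rho_1(h)=\bar\rho_{x,r}(\iota h\iota),\quad\rho_2(h)=\bar\rho_{x,r}(h),\quad\rho_3(h)=\bar\rho_{x',r}(\iota h\iota),\quad\rho_4(h)=\bar\rho_{x',r}(h).
\]
The representations $\rho_1$ and $\rho_3$ belong to the conjugate surfaces. Let $\mathbf H\subset\PGL_2^4$ be the identity component of the Zariski closure of the joint image over $\Qb_r$. Taking $\gamma=\iota h$, we find that
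\begin{equation}\label{eq:traces}
\tr\Ad(g_1g_2)=\tr\Ad(g_3g_4)\qquad\text{on }\mathbf H.
\end{equation}
By Ohta's theorem, $\mathbf H$ surjects onto each factor. By Goursat's lemma it is a product of twisted diagonals, indexed by the blocks of a partition of $\{1,2,3,4\}$.

Suppose that no block meets both $\{1,2\}$ and $\{3,4\}$. Then there is $w\in\PGL_2$ such that $\mathbf H$ contains $(wgw^{-1},g,1,1)$ for all $g$. By \eqref{eq:traces}, $\tr\Ad(wgw^{-1}g)=3$ for all $g$. If $w$ is semisimple, this fails for a general $g$ in a maximal torus containing $w$. If $w$ is unipotent, the map $g\mapsto wgw^{-1}g$ has invertible differential $1+\Ad w$ at the identity. It is then dominant, and the equality fails again.

So some $\rho_i$ with $i\leqslant2$ is conjugate, on an open subgroup, to some $\rho_j$ with $j\geqslant3$. The corresponding two-dimensional representations have the same determinant, so they differ by a character of order at most $2$. They are isomorphic on a smaller open subgroup. Faltings' isogeny theorem \cite{Fa} finishes the proof.
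\end{proof}

\begin{lem}\label{lem:class}
Each $\Qb$-isogeny class contains only finitely many non-CM points of $X_U(L)$.
\end{lem}

\begin{proof}
Fix one such point $x$, and let $x'$ be another. By the Skolem--Noether theorem there is an $\cO_B$-linear isogeny $A_{x'}\to A_x$. The group of $\cO_B$-linear homomorphisms is infinite cyclic, so $G_L$ acts on it by signs. Hence the Tate module of $A_{x'}$ defines a $G_L$-stable $\hat\cO_B$-lattice in the rational adelic Tate module of $A_x$. Its homothety class determines $A_{x'}$ with its $\cO_B$-action.

As $L/K$ is abelian, Ohta's theorem shows that $\rho_x(G_L)$ contains the closed commutator subgroup of an open subgroup of $\hat\cO_B^\times$. That subgroup is open in the group of elements of reduced norm one. At each prime it fixes finitely many homothety classes of lattices, and at almost every prime it fixes just one. This leaves finitely many surfaces, each with finitely many level structures.
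\end{proof}

\begin{lem}\label{lem:cm}
Only finitely many CM points of $X_U(L)$ are not Heegner points.
\end{lem}

\begin{proof}
Suppose that $x\in X_U(L)$ has CM by an order $\cO'$ in a field $K'\neq K$. The ring class field $H'$ of $\cO'$ lies in $K'(x)\subset K'L$, by \cite{Sh}. So $KH'$ is abelian over $K$.

The group $P=\Gal(KH'/KK')$ has index at most $2$ in ${\rm Pic}(\cO')$. An element of $G_K\smallsetminus G_{K'}$ acts on $P$ both trivially and by inversion, so $2P=0$. Also $P$ is a subquotient of $\Gal(L/K)$, so it has a bounded number of generators. Thus the class number of $\cO'$ is bounded. By Heilbronn's theorem there are finitely many such orders, and each gives finitely many points.
\end{proof}

\section{Main results}

\subsection{Finite generation}

\begin{proof}[Proof of Theorem~C]
Let $\cG$ be the Galois group in question. We may enlarge $S$ so that it has at least two elements and contains $r$, $p$ and the prime factors of $c$. Let $\Delta_L=\Gal(L/K_\infty)$. Take $k$ as in Section~\ref{sec:units}, large enough to contain the values of all characters $\Delta_L\to\overline{\F}_r^\times$. By Shapiro's lemma,
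\[
\Hom(\cG,k)=\Sel_\ell(k[\Delta_L]),
\]
and it suffices to show that this group is finite.

Since $\Gal(L/K)\simeq\Delta_L\times\Z_p$, each composition factor of $k[\Delta_L]$ is $k(\chi)$ for a character $\chi$ of $\Gal(L/K)$. Each $\Sel_\ell(k(\chi))$ is finite by Theorem~\ref{thm:selmer}.

Let $0\to V'\to V\to V''\to0$ be an exact sequence of subquotients of $k[\Delta_L]$. The decomposition groups above $\ell$ act trivially on $V$, so the local maps $H^1(V')\to H^1(V)$ at those primes are injective. Hence
\[
\Sel_\ell(V')\longrightarrow\Sel_\ell(V)\longrightarrow\Sel_\ell(V'')
\]
is exact. The result follows by induction on the length.
\end{proof}

Let $K[S^\infty]$ be the union of the ring class fields whose conductor is supported on $S$.

\begin{cor}\label{cor:T}
Let $r\in\cS$, and let $S\subset\cS$ be a finite set containing the prime factors of $cp$. There is a finite set $T$ of inert primes, not containing $p$, with the following property. Every pro-$r$ extension of $L$ that is unramified outside $S$ and totally split above $T$ lies in $K[S^\infty]$.
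\end{cor}

\begin{proof}
Choose an inert prime $\ell\neq p$, and let $\cG$ be as in Theorem~C. Let $\mathcal N\subset\cG$ be the closed subgroup generated by all Frobenius elements above inert primes other than $p$. Its fixed field $L'$ is Galois over $\Q$.

By Chebotarev's theorem, every element of $\Gal(L'/\Q)$ outside $\Gal(L'/K)$ is an involution. So $L'/K$ is abelian, and the transfer $G_\Q^{\rm ab}\to\Gal(L'/K)$ is trivial. Class field theory gives $L'\subset K[S^\infty]$.

Now $\cG/\mathcal N$ is a finitely generated abelian pro-$r$ group, so $H^2(\cG/\mathcal N,\F_r)$ is finite. As $H^1(\cG,\F_r)$ is finite, so is $H^1(\mathcal N,\F_r)^{\cG}$. Hence finitely many of the Frobenius elements generate $\mathcal N$ as a closed normal subgroup. Let $T$ consist of $\ell$ and the primes below them.
\end{proof}

\subsection{Deep level}

\begin{proof}[Proof of Theorem~A]
We may replace $U$ by $U\hat\Z^\times$. By Lemma~\ref{lem:cm}, it suffices to show that the set $\Sigma$ of non-CM points of $X_U(L)$ is finite.

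Choose a prime $\ell\mid D$ with $\ell\neq p$; then $\ell\neq r$. Let $\cG$ be the group in Theorem~C for $S=\{r\}$. For $x\in\Sigma$, the representation $\bar\rho_{x,r}$ takes values in a torsion-free pro-$r$ group. By parts (1) and (3) of Lemma~\ref{lem:local}, it is unramified outside $r$ and trivial above $\ell$. So its restriction to $G_L$ factors through $\cG$.

Let $\Phi\subset\cG$ be the set of Frobenius elements above inert primes $q\neq p$. The residue field of $L$ at such a prime is $\F_{q^2}$. By Lemma~\ref{lem:local}(2), for each $\gamma\in\Phi$ the set
\[
C_\gamma=\{t_x(\gamma):x\in\Sigma\}\subset\Z_r
\]
is finite. We claim that there are only finitely many functions $t_x|_\Phi$.

Let $\gamma_1,\dots,\gamma_n$ generate $\cG$, and view $\Ad\bar\rho_{x,r}$ as a homomorphism $\cG\to\GL_3(\Z_r)$. After splitting $\Sigma$ into finitely many parts, we may assume that the image of each $\gamma_i$ is congruent modulo $r$ to a fixed matrix $M_i$. Let $\mathcal R$ be the power series ring over $\Z_r$ in the entries of $3\times3$ matrices $X_1,\dots,X_n$. Each $x$ defines a continuous homomorphism $\mathcal R\to\Z_r$ that sends $M_i+X_i$ to $\Ad\bar\rho_{x,r}(\gamma_i)$.

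The matrices $M_i+X_i$ define a representation over $\mathcal R$ of the free profinite group on $n$ letters. Lifting $\gamma\in\Phi$ to that group and taking the trace, we get $t_\gamma\in\mathcal R$ whose value at every $x$ is $t_x(\gamma)$. Let $I$ be the intersection of the kernels of all the $x$. Then
\[
\prod_{b\in C_\gamma}(t_\gamma-b)\in I.
\]
So every $t_\gamma$ is congruent to a constant modulo each prime ideal containing $I$. Since $\mathcal R$ is Noetherian, there are finitely many minimal primes over $I$, and the kernel of each $x$ contains one of them. This proves the claim.

If $\gamma\in G_\Q$ is a Frobenius element at an inert prime other than $p$, then $\gamma^2$ maps into $\Phi$. By Chebotarev's theorem and continuity, $t_x|_\Phi$ determines $t_x(\gamma^2)$ for all $\gamma\in G_\Q\smallsetminus G_K$. Proposition~\ref{prop:goursat} now shows that $\Sigma$ meets finitely many isogeny classes. By Lemma~\ref{lem:class}, $\Sigma$ is finite.
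\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eichler}]
Put $(r,n_0)=(2,4)$ in the first case and $(r,n_0)=(3,3)$ in the second. Let $U$ be the subgroup of the Eichler level group on which the reduced norm is $1$ modulo $n_0$. Then $X_U=X_0^D(N)\otimes\Q(\mu_{n_0})$. Since $\mu_{n_0}\subset K[n_0]$, every point of $X_0^D(N)(L)$ lifts to $X_U(K[n_0cp^\infty])$.

The image of $U$ in $\PGL_2(\Q_r)$ is a pro-$r$ group, and we check that it has no element of order $r$. Let $\alpha$ and $\delta$ be the diagonal entries of a representative.
\begin{itemize}
\item For $r=2$, such an element has trace zero. Its determinant is then $-\alpha^2\equiv-1\pmod4$, which is excluded.
\item For $r=3$, the square of its trace equals its determinant. Then $\alpha^2+\alpha\delta+\delta^2\equiv0\pmod9$, which has no solution in units.
\end{itemize}
So Theorem~A applies, and gives the first assertion.

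A Heegner point of conductor $c_0p^n$, with $p\nmid c_0$, can be rational over $K_\infty$ only if $K[c_0p^n]\subset K_\infty$. If $K_\infty\neq K[p^\infty]$, this bounds $n$. It also forces $K[c_0]/K$ to be unramified, which bounds $c_0$. This gives the second assertion. Finally, if $p\geqslant11$ is unramified in $K$, then $[K[p]:K[1]]$ is greater than $1$ and prime to $p$, so $K_\infty\neq K[p^\infty]$.
\end{proof}

\subsection{Divisible discriminant}

\begin{proof}[Proof of Theorem~B]
The hypothesis excludes $K=\Q(i)$ and $K=\Q(\sqrt{-3})$. So we can choose two inert primes $\ell_1,\ell_2\equiv1\pmod{12}$, both different from $p$.

Let $S$ be the set of prime factors of $6cp$. The abelian group $\Gal(K[S^\infty]/K)$ is topologically finitely generated. Hence each intermediate field has finitely many extensions of a given degree inside $K[S^\infty]$. We can therefore choose fields
\[
L\subset L'=K[c'p^\infty]\subset L''=K[c''p^\infty]\subset K[S^\infty]
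\]
such that $L'$ contains all quadratic extensions of $L$ in $K[S^\infty]$, and $L''$ contains all cubic extensions of $L'$ in $K[S^\infty]$. Apply Corollary~\ref{cor:T} three times: to $L$ with $r=2$, to $L'$ with $r=3$, and to $L''$ with $r=2$. Let $D_0$ be the product of the distinct primes that occur in the three resulting sets or in $\{\ell_1,\ell_2\}$.

Let $D_0\mid D$. By Lemma~\ref{lem:cm}, it suffices to rule out a non-CM point $x\in X_U(L)$, and we may take $U=\hat\cO_B^\times$. We claim that $\bar\rho_{x,2}$ is unramified outside $2$ and trivial on the decomposition groups above $D_0$.

Let $\gamma$ be either an inertia element above a prime $q\neq2$, or a Frobenius element above a prime $q\mid D_0$. By Lemma~\ref{lem:local}, $\bar\rho_{x,2}(\gamma)$ has finite order. The eigenvalues of $\rho_{x,2}(\gamma)$ are roots of unity in the first case, and $q$ times roots of unity in the second. They satisfy a quadratic equation over $\Q$, so they lie in $\Q(\mu_{12})$.

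Choose $\ell_i\neq q$. The element $\rho_{x,\ell_i}(\gamma)$ of the division algebra $B_{\ell_i}$ has the same characteristic polynomial, and this polynomial splits over $\Q_{\ell_i}$. So that element is central, and the two eigenvalues coincide. Hence $\bar\rho_{x,2}(\gamma)=1$, which proves the claim.

The image of $\bar\rho_{x,2}$ is an extension of a subgroup of $S_3$ by a pro-$2$ group. We now use the three applications of Corollary~\ref{cor:T} in turn. By the first, the sign character is trivial on $G_{L'}$. By the second, the image of $G_{L''}$ in $S_3$ is trivial. By the third, $\bar\rho_{x,2}(G_{L''})$ is abelian. Since $L''/K$ is abelian, $\rho_{x,2}$ has solvable image. This contradicts Ohta's theorem.
\end{proof}

\end{document}
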